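\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\m}[1]{\mathcal{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\DF}{\mathrm{DF}}
\newcommand{\Mab}{\mathrm{M}}
\newcommand{\ext}{\ell_{\mathrm{ext}}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}

\title[Periodicity in adiabatic classes]{Extremal K\"ahler metrics and periodicity in adiabatic classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
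We show that the existence of an extremal K\"ahler metric in the class $c_1(H)+kc_1(L)$ need not become independent of $k$ as $k$ grows. For every $d\ge2$ we construct a projective manifold, with an ample line bundle $L$ and a line bundle $H$, such that for large $k$ this class contains an extremal metric exactly when $d$ does not divide $k$. Thus the adiabatic existence problem has in general no eventual answer. Moreover, a compact segment in the ample cone can enter and leave the set of extremal classes infinitely often, so relative K-stability has no locally finite wall-and-chamber structure. The periodicity comes from the Mordell--Weil lattice of a rational elliptic surface.
\end{abstract}

\maketitle

\section{Introduction}

Consider a holomorphic submersion $\pi$ between projective manifolds, with a relatively ample line bundle $H$ on the total space and an ample line bundle $L$ on the base. A line of work going back to Hong \cite{Hong} and Fine \cite{Fine} asks whether the \emph{adiabatic classes}
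\[
c_1(H)+k\,\pi^*c_1(L)
\]
contain extremal metrics when $k$ is large. Dervan and Sektnan \cite{DS1} showed that they do when the fibres have constant scalar curvature K\"ahler (cscK) metrics, the fibration has an optimal symplectic connection, the base has a twisted extremal metric, and the relevant automorphisms lift. Ortu \cite{Ortu} extended this to fibres which only degenerate to cscK manifolds, and suggested that with smooth data one can go no further. Algebraic counterparts of these conditions are studied in \cite{DS2,Hat}.

In all these results the answer is the same for every large $k$. One would therefore hope for a condition on the fibration which decides between eventual existence and eventual non-existence. We show that this dichotomy is false, already when $\pi$ is the identity.

\begin{theorem}\label{Thm:main}
Let $d\ge2$ be an integer. There exist a projective manifold $X$, an ample line bundle $L$ and a line bundle $H$ on $X$ such that, for all sufficiently large integers $k$:
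\begin{enumerate}
\item if $d\nmid k$, the class $c_1(H)+kc_1(L)$ contains an extremal K\"ahler metric;
\item if $d\mid k$, then $(X,H+kL)$ is K-unstable relative to a maximal torus, and the class contains no extremal metric.
\end{enumerate}
\end{theorem}

For $d=2$, existence depends on the parity of $k$. Taking a product gives examples with fibres of positive dimension.

\begin{corollary}\label{Cor:adiabatic}
There is a polarised holomorphic submersion, whose fibres are hyperbolic curves, such that for large $k$ the adiabatic class contains an extremal metric if and only if $k$ is odd.
\end{corollary}

Here the optimal symplectic connection condition holds trivially, and the oscillation comes from the base. There is no conflict with \cite{DS1,Ortu}. The set of extremal classes is open \cite{LS}, so the class $c_1(L)$ of Theorem \ref{Thm:main} lies on its boundary and is not itself extremal.

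\subsection*{Walls in the K\"ahler cone}
Much of the theory of canonical K\"ahler metrics is modelled on the Hermite--Einstein equation. For vector bundles, the dependence of stability on the polarisation is governed by a locally finite system of walls \cite{GT}. Khalid and Sj\"ostr\"om Dyrefelt \cite{KS} conjectured a similar picture for the J-equation, and proved it under positivity assumptions. Sektnan and Tipler \cite{ST} reduced wall-crossing for cscK metrics to finite-dimensional geometric invariant theory, near a class in which the manifold has a smooth cscK degeneration. The classes $c_1(L)+k^{-1}c_1(H)$ show that no such description of the extremal classes holds in general.

\begin{corollary}\label{Cor:walls}
There are a projective manifold and a compact segment with rational endpoints in its ample cone on which the set of extremal classes has infinitely many connected components. In particular this set is not a locally finite union of subanalytic subsets of the K\"ahler cone, and it is not definable in any o-minimal structure.
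\end{corollary}

\subsection*{The construction}
The manifold $X$ is a projective bundle over the product of a surface $\Sigma$ with many curves, where $\Sigma$ is a double cover of a rational elliptic surface $S$. We work near a polarisation for which one test configuration has vanishing relative Donaldson--Futaki invariant. For nearby polarisations we optimise this test configuration. This produces a number $\fm$, its formal invariant, and a class $N$ on $S$, which is ample when the test configuration is.

If $\fm>0$ and $N$ is ample, we prove that there is an extremal metric. If $N$ is negative on a section of $S$, Zariski decomposition lowers the invariant by a definite amount. We then find a rational line of polarisations along which $\fm$ is positive but vanishes to high order, while $N$ approaches the fibre class of $S$ along a curved path. This path leaves the nef cone once for each multiple of a fixed element of the Mordell--Weil lattice.

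Several ingredients come from earlier work. Projective bundles over products of curves whose extremal polynomial has an interior double zero were studied by Apostolov, Calderbank, Gauduchon and T{\o}nnesen-Friedman \cite{ACGT}. Tuning the curves so as to impose exact algebraic conditions is the method of Liu's counterexample to the original Yau--Tian--Donaldson conjecture \cite{Liu}; see also \cite{TZ}. The use of creases, and the compactness arguments for convex functions, follow Donaldson \cite{Don}. Our test configuration is a weighted version of those of Ross and Thomas \cite{RT}, and the idea of continuing these beyond their ample range appears in \cite{CR,Li}. The use of infinitely many $(-1)$-curves to defeat a finiteness statement is in the spirit of Lesieutre \cite{Les}. For existence we rely on the work of Apostolov, Jubert and Lahdili \cite{AJL}, and on the weighted uniform Yau--Tian--Donaldson theorem in the recent preprints of Boucksom--Jonsson \cite{BJ} and Trusiani \cite{Tru}.

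\subsection*{Outlook}
The dimension of $X$ is very large, and we have not tried to reduce it. We do not arrange for the Futaki invariant to vanish along the line, so we make no claim about the analogue of Theorem \ref{Thm:main} for cscK metrics. It would also be interesting to know whether periodicity can be caused by K-semistable fibres over a twisted cscK base.

\subsection*{Outline}
Section \ref{Sec:prelim} recalls the results we use and introduces the projective bundles. In Section \ref{Sec:tc} we describe their test configurations by divisors on $\Sigma$, and obtain a criterion for existence and an obstruction. In Section \ref{Sec:model} we construct a model polarisation and verify the criterion near it. In Section \ref{Sec:line} we construct the line of polarisations and prove Theorem \ref{Thm:main}.

\section{Preliminaries}\label{Sec:prelim}

The letters $C$ and $\delta$ denote positive constants which may change from line to line.

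\subsection{Extremal metrics and relative K-stability}
Let $(X,L_X)$ be a polarised manifold of dimension $n$, and $\bb T$ a maximal torus of automorphisms of $X$, with a lift to $L_X$. We identify $\bb T$-equivariant test configurations $(\m X,\m L)$ with finitely generated $\bb T$-invariant filtrations of the section ring, as in \cite{BHJ1}. Let $\mathrm{wt}_{m,j}$ be the sum of the jumping numbers on the weight $j$ part of $H^0(X,mL_X)$. For an affine function $l$, write
\[
\sum_j\mathrm{wt}_{m,j}=b_0m^{n+1}+b_1m^n+o(m^n),\qquad
b_0(l)=\lim_{m\to\infty} m^{-n-1}\sum_j l(j/m)\,\mathrm{wt}_{m,j}.
\]
Up to a positive factor, the relative Donaldson--Futaki invariant \cite{Sz} and, for $\m X$ normal, the relative non-Archimedean Mabuchi functional are
\[
\DF=-2b_1+b_0(\ext),\qquad \Mab=\frac{K^{\log}_{\m X/\bb P^1}\cdot\m L^n}{n!}+b_0(\ext).
\]
Here $\ext$ is the unique affine function for which $\DF$ vanishes whenever the jumping numbers are $m\,l(j/m)$ with $l$ affine.

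\begin{theorem}[\cite{SS}]\label{Thm:SS}
If $c_1(L_X)$ contains an extremal metric, then $\DF\ge0$ for every $\bb T$-equivariant test configuration.
\end{theorem}

\subsection{Projective bundles}\label{Subsec:bundles}
Let $\Sigma$ be a smooth projective surface and $E\subset\Sigma$ a smooth irreducible curve with $E^2<0$. Assume that $K_\Sigma$ and $\Theta=K_\Sigma+E$ are ample. We rescale intersection numbers and volumes on $\Sigma$ and its blow-ups by a common factor so that $E^2=-1$.

Let $B=\prod_aB_a$ be a product of curves of positive genus. Given $r\ge3$ and line bundles $A$ on $\Sigma$ and $M=\boxtimes_aM_a$ on $B$, consider the bundles of rank one quotients
\[
X=\bb P\big(\m O\oplus(A\boxtimes M)^{\oplus r}\big)\to\Sigma\times B,\qquad
Y=\bb P\big(\m O\oplus A^{\oplus r}\big)\to\Sigma .
\]
Thus $X$ is a bundle over $B$ with fibre $Y$. Since $\Sigma\times B$ is not uniruled, a torus of automorphisms acts trivially on it. Hence the fibrewise torus $\bb T=(\bb C^*)^r$ is maximal for $X$, and likewise for $Y$.

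We use the $\bb Q$-line bundles $L_X=\m O(1)+L_0+L_B$ and $L_Y=\m O(1)+L_0$, where $L_0$ comes from $\Sigma$ and $L_B=\boxtimes_aL_a$. For $0\le x\le1$ put
\[
c(x)=L_0+xA,\qquad p(x)=c(x)\cdot E,\qquad h=\Theta\cdot E .
\]
Fix numbers $n_a>0$ and write
\[
\deg(L_a+xM_a)=n_a\ell_a(x),\qquad \deg K_{B_a}=n_a\kappa_a .
\]
We assume that $c(x)$ is ample and $\ell_a(x)>0$ on $[0,1]$, so that $L_X$ is ample. The moment polytope is the simplex $\Delta=\{y\in\bb R_{\ge0}^r: |y|\le1\}$, where $|y|=\sum y_i$. We always write $x=|y|$. The weight $my$ part of $H^0(X,mL_X)$ is
\[
H^0(\Sigma,mc(x))\otimes H^0(B,m(L_B+xM)).
\]
By symmetry $\ext$ depends only on $x$. Define
\begin{equation}\label{Eq:weights}
q=\prod_a\frac{\ell_a}{\ell_a(0)},\qquad v=x^{r-1}q,\qquad
w=\frac{r(r-1)}x-\sum_a\frac{\kappa_a}{\ell_a}-\ext .
\end{equation}
The multiplicity of $H^0(\Sigma,mc(x))$ in $H^0(X,mL_X)$ is
\begin{equation}\label{Eq:mult}
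\binom{mx+r-1}{r-1}\prod_an_a\Big(m\ell_a-\frac{\kappa_a}2\Big)
=C\,m^{n-3}\,v\Big(1+\frac{w+\ext}{2m}\Big)+O(m^{n-5}).
\end{equation}
We absorb the positive constant, and the rescaling of intersection numbers, into $b_0$, $b_1$, $\DF$ and $\Mab$. By Riemann--Roch on $\Sigma$ and the trapezium rule in $x$, the condition defining $\ext$ is
\begin{equation}\label{Eq:balanced}
\int_0^1v\Big(\frac w2c^2-K_\Sigma\cdot c\Big)l\dd x+\frac12v(1)\,c(1)^2\,l(1)=0\qquad\text{for all affine }l .
\end{equation}

A $\bb T$-equivariant test configuration $\m Y$ for $Y$ induces a test configuration $\m X$ for $X$, which is a bundle over $B$ with fibre $\m Y$. Recall that $\mathrm J(\m Y)$ is the difference between the maximum and the mean of the limiting distribution of jumping numbers. We write $\mathrm J_{\bb T}(\m Y)$ for its infimum over all twists of the jumping numbers by linear functions of $y$.

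\begin{theorem}[\cite{AJL,Tru}]\label{Thm:YTD}
Assume that $w-r(r-1)/x>0$ on $[0,1]$. Suppose there is $\delta>0$ such that $\Mab(\m X)\ge\delta\,\mathrm J_{\bb T}(\m Y)$ for all normal ample $\bb T$-equivariant test configurations $\m Y$ for $(Y,L_Y)$. Then $c_1(L_X)$ contains an extremal metric.
\end{theorem}

Indeed, $X$ is a semisimple principal fibration with fibre $Y$. Its relative Mabuchi functional restricts to the weighted Mabuchi functional of $Y$ with weights $q$ and $q(\ext+\sum\kappa_a/\ell_a)$. By \cite[Theorem 2]{AJL}, $X$ has an extremal metric if the latter functional is coercive modulo $\bb T$. The second weight is negative and the weighted Futaki invariant vanishes, so this is a relative weighted Mabuchi functional, with extremal function $-1$. By \cite[Theorem C]{Tru} its coercivity is equivalent to $\bb T$-uniform weighted K-stability. Finally, the weighted non-Archimedean Mabuchi functional of $\m Y$ is a positive multiple of $\Mab(\m X)$, since both are slopes at infinity of the same functional \cite{BHJ2,BJ}.

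\subsection{Two elementary lemmas}
The first lemma is a version for surfaces of the minimal slope inequality for the J-equation; compare \cite{DMS}.

\begin{lemma}\label{Lemma:Hodge}
Let $c',P,\Theta'$ be real divisor classes on a smooth projective surface and let $w>0$. Suppose that $P$, $\Theta'$ and $wc'-\Theta'$ are nef, that $c'-P$ is pseudoeffective, and that $\frac w2c'^2\ge\Theta'\cdot c'$. Then
\[
\frac w2(c'^2-P^2)\ge\Theta'\cdot(c'-P).
\]
\end{lemma}
\begin{proof}
Put $D=wP-\Theta'$ and $D'=wc'-\Theta'$. We are given $\Theta'^2\le D'^2$ and must show $D^2\le D'^2$. We may assume $D^2>0$, so that $D$ or $-D$ is big. In the first case $D^2\le\vol(D)\le\vol(D')=D'^2$. In the second case $D^2\le\vol(-D)\le\vol(\Theta')=\Theta'^2$.
\end{proof}

\begin{lemma}\label{Lemma:affine}
A convex function on the interior of a simplex is affine if it is affine on the rays from one vertex and on the slices parallel to the opposite face.
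\end{lemma}
\begin{proof}
In standard coordinates the function is $a(y/|y|)+|y|\,b(y/|y|)$ with $a,b$ affine. The second term is linear. The first, call it $\psi$, is smooth, convex and homogeneous of degree zero. Thus $(\nabla^2\psi)y=-\nabla\psi$ and $\langle(\nabla^2\psi)y,y\rangle=0$, which forces $\nabla\psi=0$.
\end{proof}

\section{Test configurations of projective bundles}\label{Sec:tc}

We keep the notation of \S\ref{Subsec:bundles}, and assume that $w-r(r-1)/x>0$ on $[0,1]$.

\subsection{A criterion for existence}

\begin{definition}
A \emph{profile} consists of a smooth blow-up $\Sigma'\to\Sigma$, a bounded concave function $g$ on $[0,1]$, and effective $\bb R$-divisors $Z(x,\lambda)$ on $\Sigma'$, for $\lambda\le g(x)$. We require that the coefficients of $Z$ are convex in $(x,\lambda)$, that $Z=0$ for $\lambda$ below some constant, and that $P=c(x)-Z$ is nef. Profiles over $\Delta$ are defined in the same way.
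\end{definition}

Note that $Z$ is non-decreasing in $\lambda$. To a profile we attach the functions
\begin{gather*}
\tilde e=\frac12\int_{-\infty}^{g}(c^2-P^2)\dd\lambda,\qquad e=\tilde e-\frac12gc^2,\\
\tilde e_\Theta=\int_{-\infty}^g\Theta\cdot(c-P)\dd\lambda,\qquad e_\Theta=\tilde e_\Theta-g\,\Theta\cdot c,\\
f(x,u)=-\sup\{\lambda\le g(x):\ord_EZ(x,\lambda)\le u\}\qquad(u\ge0).
\end{gather*}
The function $f$ is bounded, convex, non-increasing in $u$, and satisfies $f\ge-g$. For a profile over $[0,1]$ set
\begin{equation}\label{Eq:F}
\m F(Z)=\int_0^1v\big(we-e_\Theta+p\,f(x,0)\big)\dd x+v(1)e(1).
\end{equation}
By \eqref{Eq:balanced}, $\m F$ is unchanged when $\lambda$ is shifted by an affine function of $x$. After such a shift the profile is \emph{normalised}, meaning that $g\le0$ and $g(\frac12)=0$.

\begin{lemma}\label{Lemma:threehalves}
For every profile, $\int_{-\infty}^g c\cdot(c-P)\dd\lambda\le\frac32\tilde e$.
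\end{lemma}
\begin{proof}
Fix $x$ and put $\psi(\lambda)=c\cdot Z/c^2\in[0,1]$. By the Hodge index theorem, $\frac12(c^2-P^2)\ge c^2(\psi-\frac12\psi^2)$. So it suffices to show $\int\psi^2\le\frac23\int\psi$. Since $\psi$ is convex and non-decreasing, the length of $\{\psi>a\}$ is a convex function of $a\in[0,1]$ which vanishes at $1$. It is therefore a positive combination of the functions $(b-a)_+$ with $b\le1$. Such a function contributes $b^3/3$ to $\int\psi^2$ and $b^2/2$ to $\int\psi$.
\end{proof}

\begin{proposition}\label{Prop:criterion}
Suppose there is $\delta>0$ such that $\m F(Z)\ge\delta\int_0^1ve\dd x$ for all normalised profiles. Then $c_1(L_X)$ contains an extremal metric.
\end{proposition}
\begin{proof}
We check the hypothesis of Theorem \ref{Thm:YTD}.

\emph{Step 1: the profile of a test configuration.} Replace $\m Y$ by a normal equivariant model dominating $Y\times\bb P^1$. By \cite[\S\S4--5]{BHJ1}, its filtration is given by finitely many inequalities $\mathrm v_i(s)+ma_i\ge\lambda$, one for each component of the central fibre. The valuations $\mathrm v_i$ are $\bb T$-invariant, one of them is trivial, and each restricts to a divisorial or trivial valuation of $\bb C(\Sigma)$. Choose $\Sigma'$ on which all the resulting divisors appear. The part of weight $my$ and level $m\lambda$ of the filtration is then
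\[
H^0\big(\Sigma',mc(x)-\lceil mD(y,\lambda)\rceil\big)\quad\text{if }\lambda\le g_0(y),
\]
and zero otherwise. Here $g_0$ is concave and piecewise affine, while $D$ is effective, convex, piecewise affine and zero for $\lambda\ll0$.

Let $g(y)$ be the largest $\lambda\le g_0(y)$ for which $c-D$ is pseudoeffective. For $\lambda\le g(y)$ let $Z$ be the sum of $D$ and the negative part of the Zariski decomposition of $c-D$. This is the least divisor $Z\ge D$ with $c-Z$ nef, so it is convex. We have obtained a profile over $\Delta$. Since $\vol(c-D)=P^2$, the function $e$ is continuous on $\Delta$, and
\[
b_0(l)=-\int_\Delta l\,q\,e\dd y .
\]
Here $y=x\zeta$ and $\mathrm dy=x^{r-1}\mathrm dx\,\mathrm d\zeta$, where $\mathrm d\zeta$ is the uniform probability measure on $\{|\zeta|=1\}$.

\emph{Step 2: a lower bound.} Let $D_X\subset X$ be the sum of the $r+1$ coordinate hyperplanes and the preimage of $E$, and let $\m D$ be the corresponding horizontal divisor in $\m X$. The pair $(X,D_X)$ has simple normal crossings and $K_X+D_X=\Theta+K_B$. Its log discrepancies are non-negative and $\m L$ is relatively nef, so by \cite[\S4]{BHJ1}
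\[
K^{\log}_{\m X/\bb P^1}\cdot\m L^n\ge(\Theta+K_B)\cdot\m L^n-\m D\cdot\m L^n .
\]
The first term on the right, divided by $n!$, is the derivative of $b_0$ when $\m L$ is replaced by $\m L+\eps(\Theta+K_B)$. This replacement does not change $D$ or $g_0$. Since $\vol(c+\eps\Theta-D)\ge P^2+2\eps\,\Theta\cdot P$ for $\lambda\le g$, the derivative is at least
\[
-\int_\Delta q\Big(e_\Theta+e\sum_a\frac{\kappa_a}{\ell_a}\Big)\dd y .
\]
For a component $\m D'$ of $\m D$, the number $\m D'\cdot\m L^n/n!$ is the leading coefficient of the total weight of the quotient filtration on that component. For a coordinate hyperplane this is $-\int qe$ over the corresponding facet of $\Delta$, for the lattice measure $\mathrm d\varsigma$ normalised like $\mathrm dy$. For the preimage of $E$ it is at most $-\int_\Delta q\,p\,f(y,0)\dd y$, because sections of level greater than $-mf(y,0)$ vanish along $E$. Hence
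\begin{equation}\label{Eq:lower}
\Mab\ge\int_\Delta q\Big(\Big(w-\frac{r(r-1)}x\Big)e-e_\Theta+pf(y,0)\Big)\dd y+\int_{\partial\Delta}qe\dd\varsigma .
\end{equation}

\emph{Step 3: reduction to rays.} On a slice $\{|y|=x\}$ the class $c$ is constant, and $e$ is convex. To see this, fix a flag on $\Sigma'$ and translate the Okounkov body \cite{LM} of $P(y,\lambda)$ by the valuation vector of $Z(y,\lambda)$. These bodies lie in the body of $c$, and they form a convex family in $(y,\lambda)$ because $Z$ is convex. So they are the superlevel sets of a jointly concave function, whose integral over the body of $c$ is $-e(y)$ up to our normalisation. This is the concave transform of \cite{BC}.

Let $\bar e(x)$ and $\bar e_\partial(x)$ be the means of $e$ over the slice and over its boundary, and let $x\zeta_0$ be its barycentre. Convexity along segments from the barycentre gives $r\bar e\le(r-1)\bar e_\partial+e(x\zeta_0)$. The facets $\{y_i=0\}$ contribute $\int_0^1r(r-1)x^{r-2}q\,\bar e_\partial\dd x$ to \eqref{Eq:lower}. Writing $Z_\zeta(x,\lambda)=Z(x\zeta,\lambda)$, we obtain
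\begin{equation}\label{Eq:rays}
\Mab\ge\int\m F(Z_\zeta)\dd\zeta+r\int_0^1x^{r-2}q\,\big(\bar e(x)-e(x\zeta_0)\big)\dd x .
\end{equation}

\emph{Step 4: uniformity.} The right side of \eqref{Eq:rays} is non-negative, and is unchanged when $\lambda$ is shifted by an affine function of $y$. So we may assume that $g\le0$, with equality at the barycentre of $\Delta$. Then $\mathrm J_{\bb T}\le C\int_\Delta e$.

If the required inequality fails, rescaling $\lambda$ gives a sequence of such profiles with $\int_\Delta e=1$, for which the right side of \eqref{Eq:rays} tends to zero. By hypothesis $\tilde e\to0$ in $L^1$, and the $L^1$-distance from $g$ to the functions affine on rays tends to zero. Moreover $\bar e-e(x\zeta_0)$ is the $L^1$-distance on the slice from $e$ to a supporting affine function. Since $c^2$ is bounded below, the distance from $g$ to the functions affine on slices also tends to zero.

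All norms on a space of affine functions are equivalent. Using this on rays and then on slices gives $\|g\|_{L^1(\Delta)}\le C\|g\|_{L^1(\Delta')}+o(1)$ for a fixed compact subset $\Delta'$ of the interior. A subsequence of the concave functions $g$ converges locally uniformly in the interior. The limit is affine by Lemma \ref{Lemma:affine}, hence zero by the normalisation. Thus $g\to0$ in $L^1$ and $\int_\Delta e\to0$, a contradiction.
\end{proof}

\subsection{An obstruction}
A \emph{crease} is a function $\theta(x)=\tau(1-x/\xi)$ with $\tau>0$ and $0<\xi<1$. Put
\begin{equation}\label{Eq:mu}
\mu(\theta)=\int_0^\xi v\Big(p\theta+(wp-h)\frac{\theta^2}2+w\frac{\theta^3}6\Big)\dd x .
\end{equation}

\begin{proposition}\label{Prop:obstruction}
Let $\theta$ be a crease such that $L_0-\tau E$ is big. If $\DF\ge0$ for all $\bb T$-equivariant test configurations for $(X,L_X)$, then
\begin{equation}\label{Eq:obstruction}
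\mu(\theta)\ge\frac12\int_0^\xi\!\!\int_0^{\theta(x)}vw\,\big(\vol(c-uE)-(c-uE)^2\big)\dd u\dd x .
\end{equation}
\end{proposition}
\begin{proof}
By continuity we may take $\tau$ and $\xi$ rational. For $\lambda\le0$ put $u=(\theta(x)+\lambda)_+$ and $Q=c(x)-uE$. These classes are convex combinations of $L_0-\tau E$, $c(0)$ and $c(1)$, so they are big. Let $Z$ be the sum of $uE$ and the negative part of $Q$, and let $P=c-Z$. Then $Z$ is convex. It is rational and piecewise affine, since the Zariski chambers are rational and locally finite in the big cone \cite{BKS}.

For small rational $\eps>0$ the class $P_\eps=c-(1-\eps)Z$ is ample. Filter $H^0(\Sigma,mc(x))$ by taking at level $m\lambda$ the subspace
\[
H^0\big(\Sigma,mc(x)-\lceil m(1-\eps)Z(x,\lambda)\rceil\big)
\]
if $\lambda\le0$, and zero if $\lambda>0$. This defines a multiplicative $\bb T$-invariant filtration of the section ring of $X$, whose jumping numbers have bounded denominators. It is finitely generated: over each rational simplicial cone on which $Z$ is linear, a Veronese subalgebra is a multisection ring of ample line bundles. After rescaling it therefore comes from a test configuration.

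For large $m$ the higher cohomology vanishes uniformly by Fujita's theorem, so Riemann--Roch computes all the dimensions. Wherever a coefficient of $Z$ is positive it is strictly increasing in $\lambda$, so its rounding error has mean $\frac12$ in the limit. The trapezium rule in $x$ has no boundary terms, because $v(0)=0$ and $Z(1,\lambda)=0$. Using \eqref{Eq:mult} we find
\[
\DF=\int_0^1\!\!\int_{-\infty}^0v\Big(\frac w2(c^2-P_\eps^2)-K_\Sigma\cdot(c-P_\eps)+Z_{\mathrm{red}}\cdot P_\eps\Big)\dd\lambda\dd x .
\]
Let $\eps\to0$. The bracket vanishes where $u=0$. Where $u>0$ we have $Z_{\mathrm{red}}\cdot P=E\cdot P$, as $P$ is orthogonal to the negative part of $Q$. Since $\Theta\cdot P\le\Theta\cdot Q$, the bracket is at most
\[
\frac w2(c^2-P^2)-K_\Sigma\cdot c+\Theta\cdot Q
=p+(wp-h)u+\frac w2u^2-\frac w2\big(\vol(Q)-Q^2\big).
\]
Integration gives \eqref{Eq:obstruction}.
\end{proof}

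\section{Stability near a model polarisation}\label{Sec:model}

\subsection{The rational elliptic surface}
Let $S$ be the blow-up of $\bb P^2$ at the nine base points of a general pencil of cubics. All members of the pencil are irreducible. Let $E_0$ be the class of a line and $E_1,\dots,E_9$ the exceptional curves, and put
\[
F=-K_S,\qquad E=E_1,\qquad G=E_0-E_9,\qquad\alpha=E_2-E_3 .
\]
The class $G$ defines a conic bundle. Its singular fibres consist of the sixteen curves $E_j$ and $G-E_j$ with $1\le j\le8$, which we call \emph{vertical}.

\begin{lemma}\label{Lemma:nef}
Let $D$ range over a bounded set of classes on $S$ with non-negative degree on the vertical curves. Then $D+bG$ is nef for all $b$ greater than a uniform constant, and it is ample if the degrees are positive.
\end{lemma}
\begin{proof}
With $m_j=D\cdot E_j$, we have $D+bG=(D\cdot G)E_0+\sum_{j\le8}m_j(G-E_j)+b'G$, where $b'-b$ is bounded. For $b'\ge0$ this class can only be negative on a curve $G-E_j$, which is excluded. If all the inequalities are strict, the class is interior to the nef cone.
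\end{proof}

The next lemma is the source of the periodicity. Put $\varpi=1-1/(2d^2)$.

\begin{lemma}\label{Lemma:periodic}
Let $N_k=F+\epsilon\alpha+\vartheta E$, where $\epsilon=d/k$ and $\vartheta=\epsilon^2+\varpi\epsilon^4+O(\epsilon^5)$. For large $k$ the class $N_k$ is big. If $d\nmid k$ it is ample. If $d\mid k$ there is a $(-1)$-curve $R$, whose class has norm $O(k^2)$, with $N_k\cdot R\le-\delta k^{-2}$.
\end{lemma}
\begin{proof}
We have $N_k\cdot F>0$ and $N_k^2=2\vartheta-2\epsilon^2-\vartheta^2=(2\varpi-1+o(1))\epsilon^4>0$. So $N_k$ is big, and it is ample if it is positive on the curves of negative self-intersection.

Since the elliptic fibres are irreducible, these curves are the sections. Their classes are the solutions of $R\cdot F=1$, $R^2=-1$, namely
\[
R_z=E+z+\tfrac12|z|^2F ,
\]
where $z$ runs through the lattice $\{E,F\}^\perp$, and $|z|^2=-z^2$. This lattice is even and negative definite, and it contains $\alpha$, with $|\alpha|^2=2$. Completing the square,
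\[
\frac{N_k\cdot R_z}{\vartheta}=\frac12\Big|z-\frac\epsilon\vartheta\alpha\Big|^2+\frac{\vartheta-\epsilon^2}{\vartheta^2}-1
=\frac12\Big|z-\Big(\frac kd+o(1)\Big)\alpha\Big|^2-\frac1{2d^2}+o(1),
\]
with errors independent of $z$. If $d\nmid k$ then $dz-k\alpha\neq0$, so $\frac12|z-\frac kd\alpha|^2\ge d^{-2}$ and the expression is positive for all $z$. If $d\mid k$, take $z=\frac kd\alpha$.
\end{proof}

\subsection{The model}\label{Subsec:model}
Fix the constants
\begin{gather*}
T=\tfrac9{10},\qquad\tau_*=\tfrac{99}{100},\qquad s_1=\tfrac{199}{200},\qquad\rho=T\tau_*=0.891,\\
p_*=T\tau_*^2=0.88209,\qquad\nu=2(p_*+\tau_*)=\tfrac{187209}{50000},\qquad T'=\nu-1-T=1.84418 .
\end{gather*}
Let $r$ be a large integer with $187209\mid r$ and $10^6\mid r+2$. Such $r$ exist because the two moduli are coprime. The following numbers are then integers:
\begin{align*}
\sigma&=T(r+2)(r+3),&h&=r(r+1)+2\rho(r+1)(r+2)+\rho^2(r+2)(r+3),\\
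h_1&=r(r-1)-\tfrac{T'}\nu r(r+1),&h_2&=\sigma\nu-\tfrac{T'}\nu r(r+1)+(T'-T)(r+1)(r+2).
\end{align*}
Put also $h_3=3r^2$. As $r\to\infty$,
\[
r^{-2}(h,h_1,h_2,h_3)\to(3.575\ldots,\ 0.507\ldots,\ 3.821\ldots,\ 3).
\]
For a large integer $\Lambda$ define
\begin{gather*}
L_*=\tfrac\nu2F+\tau_*E,\qquad A=\Lambda G-E_0-E,\qquad w_*(x)=\sigma+\frac{r(r-1)}x,\\
\Theta=h_1\Lambda G+h_2E_0-hE-h_3(E_2+\dots+E_8),
\end{gather*}
and $c_*(x)=L_*+xA$. With $s=x+u$, the degrees on the vertical curves are as follows, where $2\le j\le8$:
\[
\begin{array}{c|cccc}
&E&G-E&E_j&G-E_j\\\hline
c_*(x)-uE&p_*+s&\nu-p_*-x-s&\nu/2&\nu/2-x\\
\Theta&h&h_2-h&h_3&h_2-h_3
\end{array}
\]
The class $L_*$ is ample by Nakai's criterion. For $\Lambda$ large, Lemma \ref{Lemma:nef} shows that $c_*(1)$, $\Theta$, $\Theta-E$ and $\Theta-E-K_S$ are ample. By Reider's theorem the system $|2(\Theta-E-K_S)|$ is free. Let $\Sigma\to S$ be the double cover branched along a general member. We use the same letters for classes on $S$ and for their pull-backs. Then $E\subset\Sigma$ is smooth and irreducible, and $K_\Sigma+E=\Theta$. So $\Sigma$ is as in \S\ref{Subsec:bundles}, and its rescaled intersection form extends that of $S$.

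The constants are chosen to give two identities, which are checked by expanding. For
\[
\Phi(s)=Ts^{r+1}(s-\tau_*)^2,\qquad\Psi(x)=x^{r+1}(1-x)(T'+Tx),
\]
we have $\Psi'(1)=1-\nu$ and
\begin{align}
s^{-r}\Phi''(s)&=\Big(\sigma+\frac{r(r+1)}s\Big)(p_*+s)-h,\label{Eq:Phi}\\
\Xi(x):=x^{1-r}\Psi''(x)&=(xw_*-h_1)(\nu-x)-h_2x.\label{Eq:Psi}
\end{align}
For large $r$ the following hold, with $\delta_0>0$ and $C_0$ independent of $r$.
\begin{enumerate}
\item[(a)] The numbers $h_1$, $xw_*(x)-h_1$ and $\Theta\cdot\Gamma$, for $\Gamma$ vertical, are at least $\delta_0r^2$.
\item[(b)] Let $x>0$, $u\ge0$ and $s\le1$, and let $\Gamma$ be vertical. If $\Gamma\ne E$ or $s\ge s_1$, then $\big(c_*(x)-uE-\Theta/w_*(x)\big)\cdot\Gamma\ge\delta_0$.
\item[(c)] $\Xi>0$ on $[0,s_1]$, and $\Xi\ge-C_0r$ on $[0,1]$.
\end{enumerate}
Part (a) is read from the limits above. In (b), for $\Gamma\neq E$ the minimum is at $x=s=1$, where $r^{-2}w_*\to1.9$ and all three limits exceed $0.25$. For $\Gamma=E$ and fixed $s$ the minimum is at $x=s$, and it tends to $T(s-\tau_*)^2/(Ts+1)$. Part (c) holds because $\Xi=r^2(1-x)(T'+Tx)+O(r)$.

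We fix $r$ large enough for these statements, for Step 2 of Proposition \ref{Prop:stability} and for Lemma \ref{Lemma:linearisation}. All these conditions concern only the model. Other constants may depend on $r$.

\begin{definition}
A \emph{datum} is a quadruple $(L_0,\Lambda,q,w)$, where $L_0$ is a real class on $S$, and $q$ and $w-w_*$ are smooth functions on $[0,1]$. It is \emph{$\eps$-close} if
\[
|L_0-L_*|,\quad\Lambda^{-1},\quad\sup|q-1|,\quad\sup|w-w_*|
\]
are less than $\eps$. It is \emph{balanced} if it satisfies \eqref{Eq:balanced}.
\end{definition}

The quantities $c$, $p$, $v$, $\m F$ and $\mu$ make sense for any datum. We call $(L_*,\infty,1,w_*)$ the \emph{model}. After division by $\Lambda$, condition \eqref{Eq:balanced} extends analytically to $\Lambda=\infty$. For $L_0=L_*$ it reads there
\begin{equation}\label{Eq:balancedinfty}
\int_0^1v\big((xw-h_1)(\nu-x)-h_2x\big)l\dd x+v(1)(\nu-1)l(1)=0 .
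\end{equation}
For the model the left side is $\int\Psi l''$ by \eqref{Eq:Psi}, so the model is balanced.

\subsection{The critical crease}
For a polygon $\Omega$ in the quadrant $\{x,u\ge0\}$ define
\[
\m M_\Omega(f)=\iint_\Omega v\big(w(p+u)-h\big)f\dd x\dd u+\int_{\Omega\cap\{u=0\}}vpf\dd x .
\]
If $\Omega_\theta=\{x\ge0,\ 0\le u\le\theta(x)\}$ is the triangle under a crease, then
\begin{equation}\label{Eq:dmu}
\mu(\theta)=\m M_{\Omega_\theta}(\theta-u),\qquad\mathrm d_\theta\mu(l)=\m M_{\Omega_\theta}(l)\quad\text{for affine }l=l(x).
\end{equation}
For the model, $\m M_\Omega$ decomposes along the segments $x+u=s$. The part $x_0\le x\le s$ of such a segment contributes
\[
\m S_{s,x_0}(f)=\int_{x_0}^sx^{r-1}\big(w_*(p_*+s)-h\big)f\dd x+s^{r-1}(p_*+s)f(s).
\]
Put $\chi_s(x)=x^r(1-x/s)$. By \eqref{Eq:Phi},
\begin{equation}\label{Eq:slice}
\m S_{s,x_0}(f)=(p_*+s)\Big(\int_{x_0}^s\chi_s''f\dd x+s^{r-1}f(s)\Big)+\frac{\Phi''(s)}{s^r}\int_{x_0}^sx^{r-1}f\dd x .
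\end{equation}
For $x_0=0$ the large bracket equals $\int_0^s\chi_sf''$. All convex functions below are bounded.

\begin{lemma}\label{Lemma:slice}
There are $\eps_1,\delta>0$ such that, for $\tau_*-\eps_1\le s\le1$, $0\le x_0\le\eps_1$ and all convex $f\ge0$ on $[x_0,s]$,
\[
\m S_{s,x_0}(f)\ge\delta\Big(\int_{x_0}^sx^{r-2}f\dd x+s^{r-1}f(s)\Big).
\]
\end{lemma}
\begin{proof}
Let $l$ be a supporting affine function of $f$ at $s/2$. Since $f\ge0$, we have $\sup|l|\le C\int_{s/4}^{3s/4}f$. Up to non-negative jumps at the endpoints, $f-l$ is a positive combination of the functions $(x-b)_+$ with $b\ge s/2$ and $(b-x)_+$ with $b\le s/2$.

The large bracket in \eqref{Eq:slice} equals $\chi_s(b)\ge0$ on functions of the first kind. It is non-negative on those of the second kind, since $\chi_s''\ge0$ on $[0,s/2]$. On $l$ it equals $-\int_0^{x_0}\chi_s''l$. As $\Phi''>0$ on $[\tau_*,1]$, we obtain $\m S_{s,x_0}(f)\ge\delta\int x^{r-1}f$ when $\eps_1$ is small. The definition also gives, for every $s$,
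\begin{equation}\label{Eq:trivial}
\m S_{s,x_0}(f)\ge p_*\Big(\int_{x_0}^s x^{r-2}f\dd x+s^{r-1}f(s)\Big)-h\int_{x_0}^s x^{r-1}f\dd x .
\end{equation}
A convex combination of the two inequalities proves the lemma.
\end{proof}

We decrease $\eps_1$ so that also $w_*(\eps_1)p_*>h$. Let $\theta_*=\tau_*-x$, let $\Omega_*$ be its triangle, and let $\m M_*$ be the functional $\m M_{\Omega_*}$ of the model. Since $\Phi$ has a double zero at $\tau_*$, integrating \eqref{Eq:slice} gives, for smooth $f$,
\begin{multline}\label{Eq:Mstar}
\m M_*(f)=\int_0^{\tau_*}(p_*+s)\int_0^s\chi_s(x)\,\partial_x^2\big[f(x,s-x)\big]\dd x\dd s\\
+\int_0^1b^{r-1}\int_0^{\tau_*}\Phi(s)\,\partial_s^2\big[f(bs,(1-b)s)\big]\dd s\dd b .
\end{multline}
For convex $f$ the same holds with $\ge$, the second derivatives being measures. In particular $\m M_*$ vanishes on affine functions and is non-negative on convex ones.

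\begin{lemma}\label{Lemma:triangle}
There is $\delta>0$ such that every convex $f\ge0$ on $\Omega_*$ which vanishes at the barycentre satisfies
\[
\m M_*(f)\ge\delta\|f\|,\qquad\|f\|:=\iint_{\Omega_*}x^{r-2}f\dd x\dd u+\int_0^{\tau_*}x^{r-1}f(x,0)\dd x .
\]
\end{lemma}
\begin{proof}
Otherwise there are such $f_i$ with $\|f_i\|=1$ and $\m M_*(f_i)\to0$. A subsequence converges locally uniformly in the interior. By \eqref{Eq:Mstar} and Lemma \ref{Lemma:affine} the limit is affine, hence zero. By Lemma \ref{Lemma:slice} and \eqref{Eq:trivial},
\[
\m M_*(f_i)\ge\delta-h\iint_{\{s\le\tau_*-\eps_1\}}x^{r-1}f_i .
\]
Let $0<b<\eps_1$. The region $\{x\le b\}$ contributes at most $b$ to the integral. By convexity in $u$, the region $\{x\ge b,\ u\le b\}$ contributes at most $b+o(1)$. The rest contributes $o(1)$. For small $b$ this is a contradiction.
\end{proof}

By \eqref{Eq:dmu}, for the model $\theta_*$ is a critical point of $\mu$ with value zero. The Hessian there is $l\mapsto\m S_{\tau_*,0}(l^2)$, which is positive definite by Lemma \ref{Lemma:slice}. So for an $\eps$-close datum with $\eps$ small, $\mu$ has a unique critical point near $\theta_*$, and it tends to $\theta_*$ as $\eps\to0$.

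\begin{definition}
We call this point $\theta=\tau(1-x/\xi)$ the \emph{critical crease} of the datum, and we set
\[
\fm=\mu(\theta),\qquad N=L_0-\tau E .
\]
\end{definition}

For the model, $\fm=0$ and $N=\frac\nu2F$. For a general datum put $s=x+\xi u/\tau$ and
\[
\Omega=\{x,u\ge0:\ s\le s_1,\ s\le\xi+x/\eps_1\}.
\]
Write $\Omega=\{0\le x\le s_1,\ 0\le u\le U(x)\}$, and extend $U$ by zero to $[0,1]$. Then $U(x)\le\tau+Cx$. By (b) and the choice of $\eps_1$, for small $\eps$ we have
\begin{equation}\label{Eq:outer}
w(p+U)>h\qquad\text{on }(0,s_1].
\end{equation}

\begin{lemma}\label{Lemma:local}
Suppose that $\eps$ is small and $\fm\ge0$. Then $\m M_\Omega(f)\ge0$ for every convex $f\ge0$ on $\Omega$ which is non-increasing in $u$.
\end{lemma}
\begin{proof}
The region $\Omega\setminus\Omega_\theta$ is a union of segments on which $s\in(\xi,s_1]$ is constant and $\eps_1(s-\xi)\le x\le s$. On each of them the functional differs from $\m S_{s,x_0}$ by $o(1)$ times the norm in Lemma \ref{Lemma:slice}, as $\eps\to0$. So this region contributes a non-negative amount.

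Let $l$ be a supporting affine function of $f$ at the barycentre of $\Omega_\theta$. We can write $l=l_1(x)+a(\theta-u)$ with $a\ge0$, so $\m M_{\Omega_\theta}(l)=a\fm\ge0$ by \eqref{Eq:dmu}. After rescaling the two coordinates to identify $\Omega_\theta$ with $\Omega_*$, the functional $\m M_{\Omega_\theta}$ differs from $\m M_*$ by $o(1)\|\cdot\|$ on non-negative functions. Thus $\m M_{\Omega_\theta}(f-l)\ge0$ by Lemma \ref{Lemma:triangle}.
\end{proof}

\subsection{The stability inequality}

\begin{proposition}\label{Prop:stability}
There is $\eps>0$ with the following property. If an $\eps$-close datum has $\fm>0$ and $N$ ample, then there is $\delta>0$ such that $\m F(Z)\ge\delta\int_0^1ve\dd x$ for all normalised profiles.
\end{proposition}
\begin{proof}
The hypotheses persist when $w$ is replaced by $w-\delta$ for small $\delta$. So it is enough to prove $\m F(Z)\ge0$. In this proof the constants $C$ are independent of the datum.

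We begin with an estimate. Let $0\le u\le U(x)$ and $u'=\min(u,\tau)$. The class $L_0-u'E$ is nef, being a convex combination of $L_0$ and $N$. We have
\begin{equation}\label{Eq:split}
c(x)-uE=\Lambda xG+(L_0-u'E)+O(x).
\end{equation}
Since $xw$ is bounded and $(L_0-u'E)^2\ge0$, identity \eqref{Eq:Psi} gives
\begin{equation}\label{Eq:leading}
\frac w2(c-uE)^2-\Theta\cdot(c-uE)\ge\Lambda\big(\Xi(x)-C\eps\big).
\end{equation}
Put $\varphi=-g$. We claim that for every $x\in(0,1]$
\begin{equation}\label{Eq:claim}
w\tilde e-\tilde e_\Theta\ge\int_0^{U(x)}\big(w(p+u)-h\big)\big(f(x,u)-\varphi(x)\big)\dd u .
\end{equation}

\emph{Step 1: the claim for $x\le s_1$.} Fix $\lambda\le g(x)$ and put
\[
\bar u=\min(\ord_EZ,U),\qquad c'=c-\bar uE,\qquad a=\big(h-w(p+\bar u)\big)_+,\qquad\Theta'=\Theta+aE .
\]
We check the hypotheses of Lemma \ref{Lemma:Hodge} on $\Sigma'$. The divisor $c'-P=Z-\bar uE$ is effective by the negativity lemma, since its image in $\Sigma$ is effective and $P$ is nef. The class $\Theta'$ is nef because $0\le a\le h$. The inequality $\frac w2c'^2\ge\Theta'\cdot c'$ follows from \eqref{Eq:leading} and (c), as $aE\cdot c'$ is bounded.

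It remains to see that $D=wc'-\Theta'$ is nef. We have $D=w(c-uE)-\Theta$ with $u=\bar u+a/w$, and $u\le U$ by \eqref{Eq:outer}. By construction $D\cdot E\ge0$, and $D$ is positive on the other vertical curves by (b). Let $W$ be a large constant and $w_1=\min(w,W)$. By \eqref{Eq:split},
\[
D=(w-w_1)(L_0-u'E)+\Lambda(xw-h_1)G+D_1,\qquad D_1=w_1(L_0-u'E)+O(1),
\]
where the error is bounded independently of $W$. If $w\le W$, the class $D_1$ has the same vertical degrees as $D$. If $w>W$, its vertical degrees are positive for $W$ large, since those of $L_0-u'E$ are bounded below by a positive constant. So $D$ is nef by (a) and Lemma \ref{Lemma:nef}, once $\Lambda$ is large.

If $a>0$ then $\bar u<U$ by \eqref{Eq:outer}. In that case the image of $Z-\bar uE$ in $\Sigma$ does not contain $E$, so $E\cdot(c'-P)\ge0$. Thus in all cases Lemma \ref{Lemma:Hodge} gives $\frac w2(c'^2-P^2)\ge\Theta\cdot(c'-P)$. Equivalently,
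\[
\frac w2(c^2-P^2)-\Theta\cdot(c-P)\ge\int_0^{\bar u}\big(w(p+u)-h\big)\dd u .
\]
For $u<U$, the set of $\lambda\le g(x)$ with $\bar u>u$ has length $f(x,u)-\varphi(x)$. Integrating in $\lambda$ gives \eqref{Eq:claim}.

\emph{Step 2: the claim for $x>s_1$.} Put $\beta=r^{3/2}$, $\Theta'=\Theta-\beta c$ and $w'=w-\frac32\beta$. Since $\beta=o(r^2)$, statements (a), (b) and Lemma \ref{Lemma:nef} show that $\Theta'$ and $w'c-\Theta'=(w-\frac12\beta)c-\Theta$ are nef. By \eqref{Eq:leading} and (c),
\[
\frac{w'}2c^2-\Theta'\cdot c=\frac w2c^2-\Theta\cdot c+\frac\beta4c^2\ge\Lambda\Big(\Xi+\frac\beta2x(\nu-x)-C\eps\Big)>0 .
\]
Applying Lemma \ref{Lemma:Hodge}, integrating in $\lambda$ and using Lemma \ref{Lemma:threehalves}, we get
\[
w\tilde e-\tilde e_\Theta\ge\beta\Big(\frac32\tilde e-\int_{-\infty}^gc\cdot(c-P)\dd\lambda\Big)\ge0 .
\]
This is \eqref{Eq:claim}, because $U(x)=0$.

\emph{Step 3: conclusion.} Insert \eqref{Eq:claim} in \eqref{Eq:F}. Discarding the non-negative terms $v(1)\tilde e(1)$ and $\int_{s_1}^1vpf(x,0)\dd x$, we find
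\[
\m F(Z)\ge\m M_\Omega(f)+\int_0^1v\Big(\frac w2(c-UE)^2-\Theta\cdot(c-UE)\Big)\varphi\dd x+\frac12v(1)c(1)^2\varphi(1).
\]
The first term is non-negative by Lemma \ref{Lemma:local}. By \eqref{Eq:leading}, the sum of the other two is at least $\Lambda$ times
\begin{equation}\label{Eq:global}
\int_0^1\Psi''\varphi\dd x+(\nu-1)\varphi(1)-C\eps\Big(\int_0^1x^{r-1}\varphi\dd x+\varphi(1)\Big).
\end{equation}
Up to non-negative jumps at the endpoints, $\varphi$ is a positive combination of the functions $(b-x)_+$ with $b\le\frac12$ and $(x-b)_+$ with $b\ge\frac12$. On either of these the first two terms of \eqref{Eq:global} add up to $\Psi(b)\ge b^{r+1}(1-b)$, while the bracket is at most $Cb^{r+1}(1-b)$. So \eqref{Eq:global} is non-negative for small $\eps$.
\end{proof}

\section{Extremal metrics along a line of polarisations}\label{Sec:line}

Given $L_0$, $\Lambda$ and functions $q$ and $\gamma$, there is a unique balanced datum for which $w-w_*+\gamma$ is affine. The datum of a projective bundle is obtained by taking $\gamma=\sum\kappa_a/\ell_a$ modulo affine functions. We now study how $(\fm,\tau)$ depends on $q$ and $\gamma$.

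\subsection{Linearisation at the model}
Keep $L_0=L_*$ and $\Lambda=\infty$. Let $V_1,V_2,V_3\in\bb R^2$ be the derivatives of $(\fm,\tau)$ at the model, among balanced data, in the directions
\[
(\dot q,\dot\gamma)=(x,0),\qquad(-x^2,0),\qquad(0,x^2).
\]
Adding curves to $B$ will produce the first variation with either sign, but the other two only with the signs shown. This is why we need the next lemma, and why we chose $T<1$.

\begin{lemma}\label{Lemma:linearisation}
For large $r$, the numbers $\det(V_1,V_2)$ and $\det(V_1,V_3)$ are non-zero and have opposite signs.
\end{lemma}
\begin{proof}
All error terms in this proof refer to $r\to\infty$. A constant $\dot q$ or an affine $\dot\gamma$ has no effect, and we may add multiples of $V_1$ to $V_2$. So we may use the directions $(x,0)$, $(-(1-x)^2,0)$ and $(0,(1-x)^2)$.

\emph{The variation of $w$.} By \eqref{Eq:balancedinfty}, $\dot w$ is determined by requiring that $\dot w+\dot\gamma$ is affine and
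\[
\int_0^1x^r(\nu-x)\,\dot w\,l\dd x+\int_0^1\Psi\,(\dot q\,l)''\dd x=0\qquad\text{for affine }l .
\]
Up to factors $1+O(1/r)$, the measure $x^r(\nu-x)\mathrm dx$ has mass $(\nu-1)/r$ and variance $r^{-2}$, while $\int\Psi=(\nu-1)/r^2$. Both this measure and $\Psi\,\mathrm dx$ concentrate at distance $O(1/r)$ from $1$. Take $l=1$ and $l=x-\bar x$, where $\bar x$ is the mean of the first measure. In the three cases we find
\begin{equation}\label{Eq:wdot}
\dot w=2r(1-x)+O(1),\qquad\dot w=O(1),\qquad\dot w=-(1-x)^2+O(1/r),
\end{equation}
where the errors are affine functions.

\emph{The variation of the crease.} For $l$ affine in $(x,u)$, and $s=x+u$, put
\[
\m G(l)=\m M_*(\dot q\,l)+\iint_{\Omega_*}x^{r-1}(p_*+s)\,\dot w\,l\dd x\dd u .
\]
Write $\m S=\m S_{\tau_*,0}$. Differentiating \eqref{Eq:dmu} gives $\dot\fm=\m G(\tau_*-s)$, and $\m S(\dot\theta\,l)=-\m G(l)$ for affine $l=l(x)$. By \eqref{Eq:slice},
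\[
\tau_*^{-r}\,\m S\big((x/\tau_*)^j\big)=\frac{(1+\rho)j(j-1)}{(r+j-1)(r+j)}+\frac{2\rho}{r+j}.
\]
Hence the function
\[
l_1=r\Big(1+\frac1{\rho(r+2)}-\frac x{\tau_*}\Big)
\]
satisfies $\m S(xl_1)=0$ and $\m S(l_1)>0$. Therefore $\dot\tau=\dot\theta(0)=-\m G(l_1)/\m S(l_1)$.

The measure $x^{r-1}(p_*+s)\mathrm dx\,\mathrm du$ on $\Omega_*$ has mass $C_r\sim(p_*+\tau_*)\tau_*^{r+1}r^{-2}$. Under the associated probability measure, the functions
\[
z_1=r(1-s/\tau_*),\qquad z_2=ru/\tau_*
\]
converge, with all their moments, to independent exponential variables of mean one. We have $x=\tau_*-\tau_*(z_1+z_2)/r$ and $l_1=z_1+z_2+\rho^{-1}+o(1)$. Subtract a multiple of $z_1$ from $l_1$ to obtain a function $l_2$ of mean exactly zero. Its coefficients converge to those of $z_2+\rho^{-1}-(1+\rho^{-1})z_1$, so the mean of $(z_1+z_2)l_2$ tends to $-\rho^{-1}$.

The vector $C_r^{-1}(\m G(z_1),\m G(l_2))$ is obtained from $(\dot\fm,\dot\tau)$ by an invertible linear map, so we may compute in these coordinates. By Taylor expansion at $\tau_*$, the second term of $\m G$ contributes
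\[
\Big(\dot w(\tau_*)+o(\|\dot w\|),\ \ \frac{\dot w'(\tau_*)+o(\|\dot w\|)}{Tr}\Big),
\]
where $\|\cdot\|$ is a fixed norm on quadratic polynomials.

For the first term we use \eqref{Eq:Mstar}. Since $\int_0^{\tau_*}\Phi=O(\tau_*^rr^{-3})$, the second integral there is $O(C_r/r)$. In the first integral the weight $(p_*+s)\chi_s$ has mass $(1+o(1))C_r$ and concentrates at $(\tau_*,0)$. Along a segment $s=\mathrm{const}$ we have $\partial_xz_1=0$ and $\partial_xl_2=-r/\tau_*$, and $\int_0^s\chi_s=s^{r+1}/((r+1)(r+2))$; more precisely, the mass of the weight is $(1+o(1))\tau_*C_r/r$. So the first term of $\m G$ contributes
\[
\big(o(1),\ -2\dot q'(\tau_*)+o(1)\big).
\]
Combining these formulas with \eqref{Eq:wdot}, and writing $b=1-\tau_*$,
\begin{align*}
V_1&=\big(2br+o(r),\ -2-2/T+o(1)\big),\\
V_2&=\big(O(1),\ -4b+o(1)\big),\\
V_3&=\big(-b^2+o(1),\ (2b+o(1))/(Tr)\big).
\end{align*}
Thus $\det(V_1,V_2)=-8b^2r+o(r)<0$ and $\det(V_1,V_3)\to2b^2(1/T-1)>0$.
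\end{proof}

\subsection{Prescribing the expansion}
Let $\eps$ be as in Proposition \ref{Prop:stability}. We take it small enough that $\eps$-close data have $c(x)$ ample and $w-r(r-1)/x>0$, and that $\Sigma$ is defined. Put $J=4r+5$.

\begin{proposition}\label{Prop:jets}
There are an integer $\Lambda$, a rational number $\eta>0$, and finitely many rational numbers $\kappa_a\ge0$, $b_a$ and $b_a'$ with the following property. The balanced datum defined by \eqref{Eq:weights} and
\[
L_0(t)=L_*+\tfrac\nu2\eta t\,\alpha,\qquad\ell_a(t,x)=1+b_at+b_a'x
\]
is $\eps$-close for small $t$, and satisfies
\begin{equation}\label{Eq:jets}
\fm(t)=\eta t^J+O(t^{J+1}),\qquad\tau(t)=\tau_*-\tfrac\nu2\big((\eta t)^2+\varpi(\eta t)^4\big)+O(t^{J+1}).
\end{equation}
\end{proposition}
\begin{proof}
Let $\m J=\bb R[t]/(t^{J+1})$.

\emph{Step 1: a spanning property.} We claim that the vectors
\begin{equation}\label{Eq:vectors}
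\pm\frac{V_1}{1+bt},\qquad\frac{V_2}{(1+bt)^2},\qquad\frac{V_3}{(1+bt)^3}\qquad(b\in\bb R)
\end{equation}
generate $\m J^2$ as a convex cone. Otherwise some non-zero linear form is non-negative on all of them. It vanishes on $V_1\otimes\m J$, since the series $(1+bt)^{-1}$ span $\m J$. By Lemma \ref{Lemma:linearisation} we obtain a non-zero linear form $\psi$ on $\m J$ with
\[
\psi\big((1+bt)^{-2}\big)\ge0\ge\psi\big((1+bt)^{-3}\big)\qquad\text{for all }b .
\]
The polynomial $b^2\psi((1+bt)^{-2})$ is non-negative and vanishes at $b=0$. Its derivative $2b\,\psi((1+bt)^{-3})$ is non-positive for $b>0$. So it vanishes identically, and then $\psi=0$. This proves the claim.

We can thus choose finitely many of the vectors \eqref{Eq:vectors} which span $\m J^2$ and satisfy a linear relation with all coefficients positive.

\emph{Step 2: a real solution.} To each chosen vector attach a parameter $\mathsf a$, and the following functions $\ell$ and numbers $\kappa$, according to its type:
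\begin{enumerate}
\item[(i)] $\ell=1+bt\pm\mathsf ax$, with the sign of the vector, and $\kappa=0$;
\item[(ii)] both functions $\ell=1+bt\pm\sqrt{\mathsf a}\,x$, each with $\kappa=0$;
\item[(iii)] $\ell=1+bt-\eta x$, with $\kappa=\mathsf a\eta^{-2}$.
\end{enumerate}
We also include the auxiliary functions
\[
\ell_{ij}=1+jt-i\eta x,\qquad\kappa_{ij}=\eta\qquad(1\le i\le8,\ 0\le j\le J).
\]
Type (ii) multiplies $q$ by $1-\mathsf ax^2/(1+bt)^2$. Modulo affine functions of $x$, type (iii) contributes to $\gamma$ the term
\[
\frac{\mathsf ax^2}{(1+bt)^2(1+bt-\eta x)} .
\]
Hence the datum, and with it $(\fm,\tau)$, is analytic in $t$, $\eta$, $\Lambda^{-1}$ and the parameters $\mathsf a$ near zero, where it equals the model.

First let $\eta=\Lambda^{-1}=0$. Consider the map sending the parameters $\mathsf a$ to the class of $(\fm,\tau-\tau_*)$ in $\m J^2$. It vanishes at the origin, and its partial derivatives there are the chosen vectors. So it is a submersion, and its zero set is tangent to a vector with positive entries. It therefore has regular zeros with positive entries arbitrarily close to the origin. Fix one at which the datum for $t=0$ is $\eps/2$-close.

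For $\eta=0$ this zero solves \eqref{Eq:jets}. By the implicit function theorem, \eqref{Eq:jets} has a nearby solution with all $\mathsf a>0$ for every small rational $\eta>0$ and every large integer $\Lambda$. Fix such $\eta$ and $\Lambda$, with the datum $\eps$-close at $t=0$.

\emph{Step 3: a rational solution.} Prescribe $\tau(t)$ by \eqref{Eq:jets}, and regard the Taylor coefficients of $\xi(t)$ and $\ext(t,x)$ up to order $J$ as further unknowns. Consider the following five equations in $\m J$:
\begin{equation}\label{Eq:five}
\eqref{Eq:balanced}\ \text{for }l=1,x,\qquad\mathrm d_\theta\mu(l)=0\ \text{for }l=1,x,\qquad\mu(\theta)=\eta t^J .
\end{equation}
By non-degeneracy, near our solution the first four determine the expansions of $\ext$ and of the critical crease. So \eqref{Eq:five} implies \eqref{Eq:jets}.

For fixed $\ell_a$ and $\xi(t)$, the system \eqref{Eq:five} is an inhomogeneous linear system in the non-zero $\kappa_a$ and the coefficients of $\ext$. Since $v$ and $vw$ are polynomials in $x$, it is defined over $\bb Q$ when the $\ell_a$ and $\xi(t)$ are.

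We claim that its linear part is surjective, already in the variables $\kappa_{ij}$. The function $w$ enters the five equations through the integrals of $vw$ against
\[
c^2,\qquad xc^2,\qquad p\theta_++\tfrac12\theta_+^2,\qquad x\big(p\theta_++\tfrac12\theta_+^2\big),\qquad\tfrac12p\theta_+^2+\tfrac16\theta_+^3 ,
\]
up to constant factors. At $t=0$ these functions are linearly independent. Indeed, only the first two are non-zero on $[\xi,1]$. On $[0,\xi]$ the last three span the same space as $p\theta+\frac12\theta^2$, $p\theta^2$ and $\theta^3$, which vanish to different orders at $\xi$.

A non-trivial combination of the five functions is piecewise cubic with one break point, so it changes sign at most seven times. For each $j\ge0$ the eight functions $(1-i\eta x)^{-j-1}$ form a Chebyshev system on $[0,1]$. Some combination of them therefore has the same sign changes, and is not orthogonal to it for the measure $v\,\mathrm dx$. So the five integrals are independent on the span of these eight functions.

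By the Vandermonde determinant, for fixed $i$ the series $1/\ell_{i0},\dots,1/\ell_{iJ}$ span the same space modulo $t^{J+1}$ as the series $t^j(1-i\eta x)^{-j-1}$ with $0\le j\le J$. In this basis the linear part is block triangular with surjective diagonal blocks. This proves the claim.

Now move the coefficients of the $\ell_a$ and of $\xi(t)$ to nearby rational numbers. By surjectivity the perturbed system has a solution near the original one. Its solutions form a rational affine space, so it has a nearby rational solution. The non-zero $\kappa_a$ remain positive, and the datum remains $\eps$-close for small $t$.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{Thm:main}]
Take the numbers given by Proposition \ref{Prop:jets}, and the corresponding $\Sigma$ and $A$ from \S\ref{Subsec:model}. Choose positive integers $n_a$ such that $n_a\kappa_a$ is an even integer and $n_ab_a'$ is an integer. Let $B_a$ be a curve of genus $1+\frac12n_a\kappa_a$, and $M_a$ a line bundle of degree $n_ab_a'$ on it. This defines $X$ as in \S\ref{Subsec:bundles}.

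Let $L_a(t)$ be $n_a(1+b_at)$ times a point of $B_a$, and put
\[
L_X(t)=\m O(1)+L_0(t)+L_B(t)=L_X(0)+tL'.
\]
For small rational $t$ this is an ample $\bb Q$-line bundle, whose datum is that of Proposition \ref{Prop:jets}. Let $L$ and $H$ be line bundles obtained from $L_X(0)$ and $(d/\eta)L'$ by multiplying by a common positive integer. Then $H+kL$ is proportional to $L_X(t)$ for $t=d/(\eta k)$. By \eqref{Eq:jets}, for this $t$ and large $k$,
\[
0<\fm\le Ck^{-4r-5},\qquad N=L_0(t)-\tau(t)E=\tfrac\nu2N_k,
\]
with $N_k$ as in Lemma \ref{Lemma:periodic}.

If $d\nmid k$, then $N$ is ample. Propositions \ref{Prop:stability} and \ref{Prop:criterion} give an extremal metric.

Suppose that $d\mid k$. Then $N$ is big, and the integrand in \eqref{Eq:obstruction} for the critical crease is non-negative. Let $R$ be the curve given by Lemma \ref{Lemma:periodic}. For a small constant $b>0$ independent of $k$, consider the region
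\[
0\le x\le bk^{-4},\qquad\theta(x)-bk^{-4}\le u\le\theta(x).
\]
There the class $Q=c(x)-uE$ differs from $N$ by $O(bk^{-4})$. Since $R$ has norm $O(k^2)$, we get $a:=-Q\cdot R\ge\delta k^{-2}$. The negative part of $Q$ on $S$ contains $aR$, so
\[
\vol(Q)=\vol(Q-aR)\ge(Q-aR)^2=Q^2+a^2 .
\]
As $vw\ge\delta x^{r-2}$, the right side of \eqref{Eq:obstruction} is at least
\[
\delta\,k^{-4(r-1)}\cdot k^{-4}\cdot k^{-4}=\delta k^{-4r-4}.
\]
For large $k$ this exceeds $\fm$. By Proposition \ref{Prop:obstruction} there is a $\bb T$-equivariant test configuration with $\DF<0$, and by Theorem \ref{Thm:SS} there is no extremal metric.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:adiabatic}]
Take $d=2$ and a curve $B_0$ of genus at least two. Consider $X\times B_0\to(X,L)$ with the relatively ample line bundle $H+K_{B_0}$. For large odd $k$, the product of an extremal metric with a hyperbolic metric is extremal. The manifold $X\times B_0$ is again of the form in \S\ref{Subsec:bundles}, with one more function $\ell_a$, which is constant in $x$. This changes neither $v$ nor $w$. So for large even $k$ the same obstruction applies.
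\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:walls}]
For large $k_0$, the segment from $c_1(L)$ to $c_1(L)+k_0^{-1}c_1(H)$ lies in the ample cone. By Theorem \ref{Thm:main}, extremal and non-extremal classes alternate on it infinitely often. A subanalytic or definable set meets a compact segment in finitely many connected components.
\end{proof}

\medskip\noindent\emph{Correction to the proof of Lemma \ref{Lemma:linearisation}.} The mass of the weight $(p_*+s)\chi_s$ is $(1+o(1))\tau_*C_r/r$. This is the value derived and used in the computation, and it replaces the value $(1+o(1))C_r$ in the sentence before.

\end{document}
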